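\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumitem}
\setlist[enumerate]{label=\upshape(\itshape\roman*\,\upshape)}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\sr}{\hat r}
\newcommand{\eps}{\varepsilon}
\newcommand{\HH}{\mathbb H}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\sG}{\mathsf G}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{The multicolour size-Ramsey number of grids and of minor-free graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The \emph{$s$-colour size-Ramsey number} $\sr_s(H)$ is the least number of edges in a graph all of whose $s$-edge-colourings contain a monochromatic copy of $H$. Han, Jenssen, Kohayakawa, Mota and Roberts showed that it is linear for powers of paths. We prove that $\sr_s(H^k)=O(n)$ for all fixed $s$ and $k$ whenever $H$ is an $n$-vertex graph of bounded degree that excludes a fixed minor, or an $n$-vertex subgraph of a grid of fixed dimension. In particular, grids and bounded-degree planar graphs have linear size-Ramsey numbers.
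\end{abstract}

\maketitle

\section{Introduction}

For graphs $G$ and $H$ and a positive integer $s$, write $G\to(H)_s$ if each colouring of $E(G)$ with $s$ colours has a monochromatic copy of $H$. Following Erd\H os, Faudree, Rousseau and Schelp~\cite{EFRS}, let
\[
\sr_s(H):=\min\{|E(G)|\colon G\to(H)_s\}.
\]
Beck~\cite{Beck} showed that the path $P_n$ has size-Ramsey number $O(n)$, and Friedman and Pippenger~\cite{FP} did the same for bounded-degree trees. Bounded degree alone does not give a linear bound, as R\"odl and Szemer\'edi~\cite{RSz} discovered. The largest size-Ramsey number of an $n$-vertex graph of maximum degree $\Delta\ge3$ is now known to lie between $n\exp(c\sqrt{\log n})$ and $n^{2-2/\Delta+O(\Delta^{-2})}$, by results of Tikhomirov~\cite{Tik} and of Campos, Dahia, Marciano and Mota~\cite{CDMM}.

The \emph{$k$th power} $H^k$ joins all pairs of distinct vertices at distance at most $k$ in $H$. Extending a two-colour theorem from~\cite{CJK}, Han, Jenssen, Kohayakawa, Mota and Roberts obtained the following.

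\begin{thm}[\cite{HJKMR}]\label{thm:old}
For all fixed $s$ and $k$ we have $\sr_s(P_n^k)=O(n)$.
\end{thm}

Theorem~\ref{thm:old} has been extended to graphs of bounded degree and bounded treewidth~\cite{BKM,KLWY}, and from there to hypergraphs~\cite{LPY} and to induced copies~\cite{HS}. Long subdivisions of bounded-degree graphs also have linear size-Ramsey numbers~\cite{DKN}. The basic examples of large treewidth have resisted, however. For the square grid on $n$ vertices, Clemens, Miralaei, Reding, Schacht and Taraz~\cite{CMRST} proved the bound $n^{3/2+o(1)}$, and Conlon, Nenadov and Truji\'c~\cite{CNT} lowered it to $O(n^{5/4})$. Whether $O(n)$ holds is asked, for instance, in~\cite[Question~6.2]{LPY2}. Kam\v cev, Liebenau, Wood and Yepremyan~\cite{KLWY} raised the problem for planar graphs of maximum degree $\Delta$. For these, and for every proper minor-closed class, Dragani\'c, Kaufmann, Munh\'a Correia, Petrova and Steiner~\cite{DKMPS} proved the bound $\tilde O(n^{3/2-1/(2\Delta)})$.

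We show that the correct order is linear in all these cases. This follows from one geometric statement. Let $\HH^{d+1}$ be the hyperbolic space of dimension $d+1$. A \emph{$(d,k)$-drawing} of $H$ is a map $V(H)\to\HH^{d+1}$ under which adjacent vertices are at distance at most $k$ and every unit ball receives at most $k$ vertices. Such maps are called regular in~\cite{BST}. A graph with a $(d,k)$-drawing has maximum degree bounded in terms of $d$ and $k$.

\begin{thm}\label{thm:main}
For all positive integers $s$, $d$ and $k$ there is $C$ such that, for every $n$, some graph $G$ with at most $Cn$ vertices and $\Delta(G)\le C$ satisfies $G\to(H)_s$ for all $n$-vertex graphs $H$ that have a $(d,k)$-drawing.
\end{thm}

Call a class of graphs \emph{drawable} if, for some $d$ and $k$, all its members have $(d,k)$-drawings. Taking subgraphs, disjoint unions and bounded powers preserves this property.

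\begin{thm}\label{thm:minor}
For all $h$ and $\Delta$, the class of $K_h$-minor-free graphs of maximum degree at most $\Delta$ is drawable.
\end{thm}

The grid $\ZZ^d$ is drawn in the upper half-space model by $x\mapsto(x,1)$. Moreover, Krauthgamer and Lee~\cite{KL} proved that a graph whose balls of radius $r\ge2$ have at most $r^\rho$ vertices is a subgraph of a bounded power of $\ZZ^d$, for some $d=d(\rho)$. We arrive at the following generalisation of Theorem~\ref{thm:old}.

\begin{cor}\label{cor:main}
Fix $s$, $k$, $h$, $\Delta$, $d$ and $\rho$. Then $\sr_s(H^k)=O(n)$ for every $n$-vertex graph $H$ such that
\begin{enumerate}
\item $H$ has no $K_h$ minor and $\Delta(H)\le\Delta$, or
\item $H$ is a subgraph of the grid $\ZZ^d$, or
\item every ball of radius $r\ge2$ in $H$ has at most $r^\rho$ vertices.
\end{enumerate}
\end{cor}

Hunter and Sudakov~\cite{HS} showed that a bounded-degree Ramsey graph can be turned into an induced Ramsey graph at the cost of a constant factor. Hence Corollary~\ref{cor:main} also holds for induced size-Ramsey numbers. Our proof uses compactness and gives no explicit constants.

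The host graphs in~\cite{HJKMR} are blow-ups of powers of random expanders. Ours are blow-ups of high-dimensional expanders, and the induction on the number of colours is replaced by a comparison of the colourings of overlapping cliques. Section~\ref{sec:prelim} collects the tools, Theorem~\ref{thm:main} is proved in Section~\ref{sec:main}, and Theorem~\ref{thm:minor} in Section~\ref{sec:minor}.

\section{Preliminaries}\label{sec:prelim}

We identify $\HH^{d+1}$ with $\RR^d\times(0,\infty)$. Two points $(x,y)$ and $(x',y')$ are at bounded distance if and only if $y/y'$, $y'/y$ and $\|x-x'\|/y$ are bounded. The \emph{$w$-blow-up} of a graph replaces vertices by sets of size $w$ and edges by complete bipartite graphs. The next fact is standard.

\begin{prop}\label{prop:blow}
For all $s$, $\Delta$ and $w$ there is $w'$ such that, if $\Delta(G)\le\Delta$, then in every $s$-colouring of the $w'$-blow-up of $G$ one can shrink the parts to size $w$ so that each edge of $G$ corresponds to a monochromatic complete bipartite graph.
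\end{prop}

\begin{proof}
Split $E(G)$ into $\Delta+1$ matchings. For each matching in turn, shrink the parts by applying the bipartite Ramsey theorem to its edges.
\end{proof}

A \emph{coloured graphon} is a tuple $W=(W^1,\dots,W^s)$ of symmetric measurable functions $[0,1]^2\to[0,1]$ with sum $1$. Its \emph{$r$-sample} is the random colouring of $K_r$ obtained by choosing $\xi_1,\dots,\xi_r\in[0,1]$ uniformly and giving $ij$ colour $c$ with probability $W^c(\xi_i,\xi_j)$, all independently. We regard $W^c$ as a compact self-adjoint operator on the real space $L^2[0,1]$, and write $\|W-W'\|$ for the largest operator norm of $W^c-W'^c$. For bounded kernels this norm and the cut norm define the same convergence~\cite{Lov}.

Let $\cM$ be the group of invertible measure-preserving maps of $[0,1]$. It acts orthogonally on $L^2$ by $\psi\phi=\phi\circ\psi^{-1}$. The following is the coloured form of the basic theorems on graph limits; see Abraham, Delmas and Weibel~\cite{ADW}.

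\begin{thm}\label{thm:limit}
Every sequence of coloured graphons has a subsequence whose $r$-samples converge in distribution, for all $r$, to those of a coloured graphon. If the $r$-samples of $W_t$ converge to those of $W$ for all $r$, then $\inf_{\psi\in\cM}\|\psi W_t\psi^{-1}-W\|\to0$.
\end{thm}

We now describe the structure underlying our host graphs.

\begin{defn}\label{def:sys}
An \emph{$(m,J,\lambda,C)$-system} consists of a finite set $\Omega$, surjections $v_i\colon\Omega\to V_i$ onto disjoint sets, a product of topological groups $\sG=\sG_1\times\dots\times\sG_J$, a surjection $g\mapsto[g]$ from $\sG$ to $\Omega$, compact subgroups $U_{j,i}\le\sG_j$, and symmetric stochastic $\Omega\times\Omega$ matrices $P_{j,i}$, where $i\in[m]$ and $j\in[J]$, with the following properties.
\begin{enumerate}
\item Each $v_i$ is at most $C$-to-one, and the non-zero entries of $P_{j,i}$ are at least $1/C$.
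\item If $h\in U_{j,i}$ and $i'\ne i$, then $v_{i'}([gh])=v_{i'}([g])$. If $h\in U_{j,i}$ is Haar-random, then $[gh]=z$ with probability $P_{j,i}([g],z)$.
\item $P_{j,i}$ and $P_{j',i'}$ commute whenever $j\ne j'$.
\item For each $j$, the product of $P_{j,1},\dots,P_{j,m}$, in any order, has norm at most $\lambda$ on the functions of mean zero.
\end{enumerate}
The \emph{graph} of the system is the union of the ordered cliques $K(z):=(v_1(z),\dots,v_m(z))$, $z\in\Omega$.
\end{defn}

Systems come from finite quotients of Bruhat--Tits buildings, as do the Ramanujan complexes of~\cite{LSV}. The spectral estimate below is Garland's method, in the form used in~\cite{DJ}.

\begin{lem}\label{lem:exist}
For all $m\ge3$, $J$ and $\lambda>0$ there is $C$ such that, for every $N\ge1$, there is an $(m,J,\lambda,C)$-system with $N\le|\Omega|\le CN$.
\end{lem}

\begin{proof}
Fix large distinct primes $p_1,\dots,p_J\equiv1\pmod4$. The special unitary group $\mathrm{SU}_m$ of the standard Hermitian form over $\QQ(\sqrt{-1})$ is simply connected, is compact over $\RR$, and is isomorphic over $\QQ_{p_j}$ to $\sG_j:=\mathrm{SL}_m(\QQ_{p_j})$. For $a\ge1$, let $\Gamma_a$ be the principal congruence subgroup of level $3^a$ in $\mathrm{SU}_m(\ZZ[1/(p_1\cdots p_J)])$. We use three classical facts (see~\cite[Chapters 4, 5 and 7]{PR}): $\Gamma_a$ is discrete and cocompact in $\sG$; it is torsion-free; and, by strong approximation, $\Gamma_a\sG_j$ is dense in $\sG$ for every $j$.

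For $p=p_j$, let $Q_{j,i}\le\sG_j$ be the stabiliser of $(p\ZZ_p)^i\oplus\ZZ_p^{m-i}$, a compact open subgroup. Put
\[
U_{j,i}=\bigcap_{i'\ne i}Q_{j,i'},\quad I_j=\bigcap_iQ_{j,i},\quad
\Omega=\Gamma_a\backslash\sG/\textstyle\prod_jI_j,\quad V_i=\Gamma_a\backslash\sG/\prod_jQ_{j,i},
\]
with the natural maps. The size of $\Omega$ is proportional to $[\Gamma_1:\Gamma_a]$, which is unbounded and grows by a factor of at most $9^{m^2}$ at each step. So a suitable $a$ gives the required size. Let $P_{j,i}$ be averaging over right translations by $U_{j,i}$, an orthogonal projection. Properties (i)--(iii) are then immediate, with $C$ independent of $a$.

For (iv), fix $j$ and put $P_i=P_{j,i}$, $R_i=1-P_i$, $p=p_j$ and $\theta=p^{-1/2}\le1/4$. We use the following facts about the building of $\sG_j$ (see~\cite[Section~6.9]{AB}). The groups $U_{j,i}$ generate $\sG_j$. For $i\ne i'$, the set $\langle U_{j,i},U_{j,i'}\rangle/I_j$ is the edge set of a bipartite graph whose stars are the cosets of $U_{j,i}$ and $U_{j,i'}$. This graph is the incidence graph of a projective plane of order $p$ if $i-i'\equiv\pm1\pmod m$, and is complete otherwise.

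As $\Gamma_a$ meets every compact subgroup trivially, $\Omega$ splits into copies of this edge set, on which $P_i$ and $P_{i'}$ average over stars. In the complete case the two projections commute. The non-trivial singular value of a projective plane is $\sqrt p$, so in the other case each non-zero principal angle between their ranges has cosine at most $\sqrt p/(p+1)\le\theta$. Decomposing into invariant subspaces of dimension at most two gives
\[
\|P_iP_{i'}-P_{i'}P_i\|\le\theta\qquad\text{and}\qquad R_iR_{i'}+R_{i'}R_i\succeq-\theta(R_i+R_{i'}).
\]
Hence $D=\sum_iR_i$ satisfies $D^2\succeq(1-2\theta)D\succeq D/2$. A function in the kernel of $D$ lifts to a continuous function on $\sG$ that is constant on $\Gamma_a\sG_j$, so it is constant. Thus $\|\phi\|\le2\|D\phi\|$ for all $\phi$ of mean zero.

Let $P$ be a product as in (iv). Moving $R_i$ to the right until it meets $P_i$ shows that $\|R_iP\|\le2\theta$. Therefore $\|P\phi\|\le2\|DP\phi\|\le4m\theta\|\phi\|\le\lambda\|\phi\|$, as $p$ is large.
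\end{proof}

The \emph{$t$-profile} of an edge-coloured clique is the distribution of the colouring induced on a uniformly random sequence of $t$ distinct vertices. Two cliques are \emph{$t$-similar} if their $t$-profiles have total variation distance at most $1/t$.

\begin{lem}\label{lem:similar}
Given $s$, $t$ and $\eta>0$, let $m$ be large and $\lambda$ small enough. For every $s$-colouring of the graph of an $(m,J,\lambda,C)$-system there is $B\subseteq\Omega$ with $|B|\le\eta|\Omega|$ such that the cliques $K(z)$ with $z\notin B$ are pairwise $t$-similar.
\end{lem}

\begin{proof}
Give $\Omega$ the uniform measure. Let $\phi$ and $\phi'$ be functions of mean zero that depend only on $(v_i)_{i\in I}$ and $(v_i)_{i\notin I}$, respectively. Then
\[
\langle\phi,\phi'\rangle=\Big\langle\phi,\prod_{i\notin I}P_{1,i}\prod_{i\in I}P_{1,i}\,\phi'\Big\rangle\le\lambda\|\phi\|\|\phi'\|.
\]
Two random $t$-subsets of $[m]$ intersect with probability at most $t^2/m$. So each entry of the $t$-profile of $K(z)$ has variance at most $t^2/m+\lambda$. Apply Chebyshev's inequality to the at most $s^{t^2}$ entries.
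\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

\subsection{Preliminaries and proof strategy}

Throughout this section $J=2d+1$ and $b=3J+1$. Thus $b$ is even, $b>2J$ and $b\equiv1\pmod J$. We work with a discrete model of $\HH^{d+1}$.

\begin{defn}[Nodes]
A \emph{node} of \emph{depth} $\ell\ge0$ is a cube $b^{-\ell}(x+[0,1)^d)\subseteq[0,1)^d$ with $x\in\ZZ^d$. The node of depth $0$ is the \emph{root}. The \emph{parent} of any other node is the node of depth one less that contains it. Two nodes are \emph{adjacent} if one is the parent of the other, or if they have the same depth and share a facet. Distances between nodes refer to this bounded-degree graph.
\end{defn}

\begin{defn}[Combings]\label{def:comb}
An \emph{$R$-combing} of a graph $H$ consists of a set $X$ of at most $R|V(H)|$ nodes, closed under taking parents, and, for each $u\in V(H)$, a sequence $\gamma_0(u),\dots,\gamma_{\ell(u)}(u)=:\gamma(u)$ in $X$ starting at the root, such that
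\begin{enumerate}
\item consecutive terms are at distance at most $R$,
\item if $uv\in E(H)$ and $\ell(u)\le\ell(v)$, then $\ell(v)-\ell(u)\le R$ and $\sum_{\ell\le\ell(u)}\dist(\gamma_\ell(u),\gamma_\ell(v))\le R$,
\item $\gamma$ is at most $R$-to-one.
\end{enumerate}
\end{defn}

The proof has three steps. We map $H$ to the nodes, we map the nodes to similar cliques of a system, and we choose the image of each vertex inside its clique.

\begin{lem}[Combing]\label{lem:comb}
For all $d$ and $k$ there is $R$ such that every graph with a $(d,k)$-drawing has an $R$-combing.
\end{lem}

\begin{lem}[Routing]\label{lem:route}
For all $d$ and $t$ there is $\eta>0$ such that, for all $C$ and all multiples $m$ of $Jt$, there is $T$ with the following property. Consider an $(m,J,\lambda,C)$-system with $\lambda\le\eta$, a set $B\subseteq\Omega$, and a non-empty set $X$ of nodes closed under taking parents, where $|B|,|X|\le\eta|\Omega|$. Then there is a map $f$ from the set of all nodes to $\Omega$ such that
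\begin{enumerate}
\item for adjacent $q$ and $q'$, the cliques $K(f(q))$ and $K(f(q'))$ differ in at most $m/t$ positions,
\item $f(X)\cap B=\emptyset$, and $f$ is at most $T$-to-one on $X$.
\end{enumerate}
\end{lem}

\begin{lem}[Embedding]\label{lem:embed}
For all $s$, $d$, $\Delta$ and $R$ there is $t$ such that the following holds for all $m\ge t$. Let $H$ have maximum degree at most $\Delta$ and an $R$-combing $(X,\gamma)$. Suppose that each node $q$ is assigned an ordered $m$-clique $K_q$ of an $s$-coloured graph $G_0$, that the cliques of adjacent nodes differ in at most $m/t$ positions, and that the cliques $K_q$ with $q\in X$ are pairwise $t$-similar. Then there is a homomorphism from $H$ to one colour class of $G_0$ that sends each $u$ into $K_{\gamma(u)}$.
\end{lem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\Delta$ bound the degrees of graphs with a $(d,k)$-drawing. Take $R$ from Lemma~\ref{lem:comb}, then $t$ from Lemma~\ref{lem:embed}, and then $\eta$ from Lemma~\ref{lem:route}. Choose a multiple $m$ of $Jt$ and $\lambda\le\eta$ as in Lemma~\ref{lem:similar}. Take $C$ from Lemma~\ref{lem:exist} and $T$ from Lemma~\ref{lem:route}. Let $G_0$ be the graph of an $(m,J,\lambda,C)$-system with $Rn/\eta\le|\Omega|\le CRn/\eta$. It has $O(n)$ vertices and maximum degree at most $Cm$. Let $G$ be its $w'$-blow-up, with $w'$ given by Proposition~\ref{prop:blow} for $w=CTR$.

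Given an $s$-colouring of $G$, Proposition~\ref{prop:blow} yields an $s$-colouring of $G_0$, and Lemma~\ref{lem:similar} yields a set $B$. Take an $R$-combing of $H$ and a map $f$ as in Lemma~\ref{lem:route}. By Lemma~\ref{lem:embed} there is a monochromatic homomorphism $H\to G_0$ that sends each $u$ into $K(f(\gamma(u)))$. It is at most $CTR$-to-one, so it lifts to a monochromatic copy of $H$ in $G$.
\end{proof}

\subsection{Proofs of Lemmas~\ref{lem:comb}, \ref{lem:route} and~\ref{lem:embed}}

\begin{proof}[Proof of Lemma~\ref{lem:comb}]
Implied constants depend on $d$ and $k$ only. Let $n=|V(H)|$. We first make $H$ connected. The image of a component projects orthogonally into the segment joining two of its points at maximum distance. Move the components by isometries so that these segments lie on one line, with gaps of length $3$, and add an edge across each gap. The result is a $(d,k+3)$-drawing $u\mapsto(x_u,y_u)$ of a connected supergraph.

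This drawing has diameter $O(n)$. After a dilation and a translation we therefore have $x_u\in(0,1/2)^d$ and $b^{-O(n)}\le y_u\le1$ for all $u$. Put $\ell(u)=\lceil\log_b(1/y_u)\rceil$, and let $\gamma_\ell(u)$ be the node of depth $\ell$ containing $x_u+\frac12b^{-\ell}(1,\dots,1)$. Properties (i) and (iii) of Definition~\ref{def:comb} are clear.

Let $uv$ be an edge with $\ell(u)\le\ell(v)$. Then $\ell(v)-\ell(u)=O(1)$ and $\|x_u-x_v\|=O(b^{-\ell(u)})$. The distance from $\gamma_\ell(u)$ to $\gamma_\ell(v)$ is at most the number of points of $b^{-\ell}(\ZZ+\frac12)$ lying between the $i$th coordinates of $x_u$ and $x_v$, summed over $i$. Since $b$ is even, the sets $b^{-\ell}(\ZZ+\frac12)$ with $\ell\le\ell(u)$ are disjoint subsets of $\frac12b^{-\ell(u)}\ZZ$. This gives (ii).

Adding the vertices one at a time along a spanning tree, we see from (ii) that there are $O(n)$ distinct nodes $\gamma_\ell(u)$. Let $X$ consist of these and their ancestors. The ancestor of $\gamma_\ell(u)$ of depth $\ell'$ is within distance $d$ of $\gamma_{\ell'}(u)$, so $|X|=O(n)$.
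\end{proof}

For Lemma~\ref{lem:route} we map the nodes to a product of $J$ trees, following the idea of Buyalo, Dranishnikov and Schroeder~\cite{BDS}, and use $\sG_j$ to move along the $j$th tree. To bound the multiplicity we always move forwards in a suitable ordering of $\Omega$. This is in the spirit of the tree embedding methods of~\cite{FP,GH}.

\begin{proof}[Proof of Lemma~\ref{lem:route}]
For $j\in[J]$ let $Z_{\ell,j}=b^{-\ell}(J\ZZ+j)$. As $b\equiv1\pmod J$, we have $Z_{\ell-1,j}\subseteq Z_{\ell,j}$. For $\ell\ge1$, an \emph{$(\ell,j)$-core} is a component of
\[
\{x\in\RR^d\colon\dist(x_i,Z_{\ell-1,j})\ge Jb^{-\ell}\text{ for all }i\}.
\]
It is a closed cube bounded by hyperplanes $x_i=\xi$ with $\xi\in Z_{\ell,j}$. No $(\ell',j)$-core with $\ell'>\ell$ meets such a hyperplane. Hence, for fixed $j$, any two cores are nested or disjoint. The \emph{$j$-list} of a node $q$ consists of the $(\ell,j)$-cores containing $q$ with $\ell$ at most the depth of $q$, in increasing order of $\ell$.

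\begin{claim}\label{cl:cores}
Every node of depth at least $\ell$ lies in an $(\ell,j)$-core for some $j$. The $j$-lists of two adjacent nodes are equal, or one is obtained from the other by appending one core.
\end{claim}

\begin{proof}
Since $b>2J$, each coordinate of the centre of the node is within $Jb^{-\ell}$ of at most one set $Z_{\ell-1,j}$. As $J>d$, the centre, and hence the node, lies in some $(\ell,j)$-core.

The second statement is clear for a node and its parent. For two nodes sharing a facet, take the least $\ell$ for which an $(\ell,j)$-core appears in exactly one list. The shared facet lies on the boundary of that core. So the other node lies in no $(\ell,j)$-core, and neither node lies in an $(\ell',j)$-core with $\ell'>\ell$.
\end{proof}

Let $L=Jt$, and split $[m]$ into $L$ blocks of equal size, indexed modulo $L$. The \emph{phase} of an $(\ell,j)$-core is its position, modulo $L$, in any $j$-list containing it. A \emph{letter} for this core is a product $\prod_ih_i$, where $h_i\in U_{j,i}$ and $i$ runs in increasing order through the block given by the phase. In a \emph{random letter} the $h_i$ are independent and Haar-random. We shall choose $g_0\in\sG$ and a letter $w(c)$ for each core $c$, and put
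\[
f(q)=\Big[g_0\prod_{j=1}^J\ \prod_{c\text{ in the $j$-list of }q}w(c)\Big].
\]
Distinct factors $\sG_j$ commute. By Claim~\ref{cl:cores}, the group elements of adjacent nodes thus differ by right multiplication by at most $J$ letters or their inverses. This changes at most $Jm/L=m/t$ positions, so (i) holds for every choice.

\smallskip\noindent\emph{Trajectories.} Put
\[
\rho=JL,\quad r=J\rho,\quad \Pi=(L+1)^r,\quad N=(Jb^\rho)^d,\quad M=4N,\quad \eps=\frac1{8NM^r},\quad\kappa=\frac{\eps}{4\Pi},
\]
and define $\eta$ by $(\Pi(r+1)/\eps+\rho)\eta=\kappa/4$. These numbers depend on $d$ and $t$ only. Let $T_0=2C^{mr}$.

Call a node of $X$ \emph{marked} if $\rho$ divides its depth. After adding descendants we may assume that every node of $X$ contains a marked node, and that $|X|\le\rho\eta|\Omega|$. We choose the letters in \emph{epochs} $e=1,2,\dots$. Epoch $e$ has $r$ \emph{rounds}, one for each pair $(\ell,j)$ with $(e-1)\rho<\ell\le e\rho$, in lexicographic order. In round $(\ell,j)$ we treat the $(\ell,j)$-cores. Each of them contains at most $N$ marked nodes of depth $e\rho$, and a core containing none gets an arbitrary letter.

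A marked node $q$ of depth $e\rho$ has a \emph{trajectory} $z_0,\dots,z_r\in\Omega$. It starts at the image of the ancestor of $q$ of depth $(e-1)\rho$. In each round we multiply by the letter of the core containing $q$, if there is one. So $z_r=f(q)$, and the images of the intermediate ancestors of $q$ lie on the trajectory. The \emph{pattern} $\pi$ of $q$ records, for each round, whether there is such a core and, if so, its phase. At most $\Pi$ patterns occur.

With random letters, the trajectory is a Markov chain whose transition matrices are doubly stochastic and determined by $\pi$. Let $P_\pi$ be their product. By Claim~\ref{cl:cores}, some $j$-list gains at least $L$ cores during the epoch, and their phases are consecutive. By properties (iii) and (iv) of Definition~\ref{def:sys}, $P_\pi$ has norm at most $\lambda$ on functions of mean zero. Let $A=\sum_\pi(P_\pi+P_\pi^{\mathsf T})$, and write $A(z,S)$ and $A(S,S)$ for the corresponding sums of entries. Then
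\begin{equation}\label{eq:sparse}
A(S,S)\le2\Pi(\lambda+|S|/|\Omega|)|S|\le\eps|S|\qquad\text{whenever }|S|\le\kappa|\Omega|.
\end{equation}

\smallskip\noindent\emph{The ordering.} Let $B'\supseteq B$ consist of $B$ and all $z$ from which, for some pattern, the chain visits $B$ with probability greater than $\eps$. By Markov's inequality, $|B'|\le\Pi(r+1)|B|/\eps$. To \emph{close} a set $S$, keep adding elements $z$ with $A(z,S)>\eps$ while this is possible. Let $S_0$ be the closure of $B'$. Just before epoch $e$, form $S_e$ by adding to $S_{e-1}$ the images of the marked nodes of depth $(e-1)\rho$, and closing.

These sets remain small. Indeed, at most $|B'|+|X|\le\kappa|\Omega|/4$ elements are added other than by closing. Each closing step increases $A(S,S)$ by more than $2\eps$. So, as long as~\eqref{eq:sparse} applies, closing steps account for at most half of $S$, and $|S|\le\kappa|\Omega|/2$. Since $\kappa|\Omega|\ge4$, this bound persists as elements are added one by one. In particular, we can choose $g_0$ with $[g_0]\notin S_0$.

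Order $S_0$ arbitrarily, and follow it by $S_1\setminus S_0$, $S_2\setminus S_1$, and so on. By~\eqref{eq:sparse}, every non-empty $S\subseteq S_e\setminus S_{e-1}$ has an element $z$ with $A(z,S)\le\eps$. We order $S_e\setminus S_{e-1}$ by repeatedly placing such an element last. During epoch $e$, elements outside $S_e$ count as later than all of $S_e$. Since all the sets $S_i$ are closed,
\begin{equation}\label{eq:back}
A\big(z,\{z'\in S_e\colon z'\preceq z\}\big)\le2\eps\qquad\text{for all }z\notin S_0.
\end{equation}
A trajectory \emph{fails} if it visits $B$ or if $z_r\preceq z_0$. A random trajectory from $z_0\in S_e\setminus S_0$ fails with probability at most $3\eps$.

\smallskip\noindent\emph{Choosing the letters.} A \emph{history} of length $i$ is a tuple $\omega=(\pi;z_0,\dots,z_i)$ which the chain with pattern $\pi$, started at $z_0$, follows with probability $p(\omega)>0$. Note that $T_0p(\omega)\ge1$. Let $\nu(\omega)$ count the marked nodes, over all epochs so far, whose pattern and trajectory, as far as it has been chosen, begin with $\omega$.

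\begin{claim}\label{cl:letters}
The letters can be chosen so that every history $\omega$ of length $i$ satisfies
\begin{equation}\label{eq:inv}
\nu(\omega)\le2M^iNT_0\,p(\omega),\qquad\text{and}\qquad\mathbb P(\text{failure}\mid\omega)\le3\eps M^i\ \text{ if }\nu(\omega)>0,
\end{equation}
and so that the marked nodes are mapped outside $S_0$, at most $T_0$ to each element.
\end{claim}

\begin{proof}
Suppose this holds before epoch $e$. Then~\eqref{eq:inv} holds for $i=0$ also when the nodes of depth $e\rho$ are counted, since $b^{\rho d}\le N$. In the $i$th round, a node lying in no core has just one possible extension of its history, and this extension inherits~\eqref{eq:inv}.

Treat the cores of the round one at a time. Consider a marked node of depth $e\rho$ in the current core, with history $\omega$ of length $i-1$. Call an extension $\omega'$ \emph{full} if $\nu(\omega')\ge M^iNT_0p(\omega')$. As $\sum_{\omega'}\nu(\omega')\le\nu(\omega)$, a random letter leads to a full extension with probability at most $2/M$. By Markov's inequality, it raises the conditional probability of failure above $3\eps M^i$ with probability at most $1/M$. Since $3N/M<1$, some letter avoids both events for all such nodes in the core. Choose it. Only counts of extensions that were not full increase, each by at most $N\le M^iNT_0p(\omega')$. So~\eqref{eq:inv} is preserved.

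At the end of the epoch no trajectory fails, because $3\eps M^r<1$. In particular, none ends in $S_0$. By~\eqref{eq:inv} and~\eqref{eq:back}, the number of marked nodes mapped so far to a given $z\notin S_0$ is at most
\[
1+\sum_\pi\sum_{z_0\in S_e,\ z_0\prec z}2M^rNT_0\,P_\pi(z_0,z)\le1+4\eps M^rNT_0\le T_0,
\]
where the first term accounts for the root.
\end{proof}

As no trajectory fails, $f(X)$ avoids $B$. By~\eqref{eq:inv} and double stochasticity, for each $i$ and $z$ at most $2\Pi M^rNT_0$ trajectories have $z_i=z$. Thus (ii) holds with $T=2(r+1)\Pi M^rNT_0$.
\end{proof}

We outline the proof of Lemma~\ref{lem:embed} before giving it. All cliques $K_q$ with $q\in X$ resemble one graphon $W$, in which we find sets $A_1,\dots,A_{\Delta+1}$ that are pairwise dense in one colour. We need copies of these sets in the cliques that nearly coincide for neighbouring vertices of $H$. The difficulty is that $W$ may have symmetries, so carrying the sets around a cycle need not return them to themselves. (Covers play a similar role in agreement testing~\cite{DD}.) We therefore carry the sets from the root along the combing, where the routes to neighbouring vertices differ in boundedly many places. The compact group in Claim~\ref{cl:group} is modelled on the automorphism group of a graphon studied by Lov\'asz and Szegedy~\cite{LS}.

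\begin{proof}[Proof of Lemma~\ref{lem:embed}]
Suppose there is a counterexample for every $t$. Below, $o(1)$ refers to $t\to\infty$ and is uniform over all nodes and vertices, and $|\cdot|$ is Lebesgue measure. Let $W_q$ be the step graphon of $K_q$, in which $\xi\in(0,1]$ stands for the vertex in position $\lceil m\xi\rceil$ and the diagonal squares have colour $1$. Pass to a subsequence along which the graphons of the roots converge to some $W$. By similarity, any choice of one node of $X$ for each $t$ gives the same limiting samples. So Theorem~\ref{thm:limit} provides $\psi_q\in\cM$ with
\begin{equation}\label{eq:close}
\|\psi_qW_q\psi_q^{-1}-W\|=o(1)\qquad(q\in X).
\end{equation}

By an \emph{eigenfunction} we mean one of some $W^c$ with non-zero eigenvalue. Eigenfunctions are bounded. Let $\mathcal A$ be the $\sigma$-algebra they generate, and put $\eps=(2s)^{-2\Delta-1}/(4\Delta)$.

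\begin{claim}\label{cl:sets}
There are a colour $c$ and sets $A_1,\dots,A_{\Delta+1}\in\mathcal A$ of positive measure, not necessarily distinct, such that
\[
\int_{S\times S'}W^c\ge|S||S'|/s-\eps|A_a||A_{a'}|\qquad\text{for all }a\ne a',\ S\subseteq A_a,\ S'\subseteq A_{a'}.
\]
\end{claim}

\begin{proof}
Let $Q$ be the $s$-colour Ramsey number of $K_{\Delta+1}$. By its spectral expansion, each $W^c$ is $\mathcal A\otimes\mathcal A$-measurable. So there is a finite partition of $[0,1]$ into sets of $\mathcal A$ such that the averages $\overline W{}^c$ of $W^c$ over products of parts satisfy $\sum_c\|W^c-\overline W{}^c\|_1\le\eps/Q^2$. Choose $Q$ parts independently, according to their measures. With positive probability, $\sum_c|W^c-\overline W{}^c|$ has average at most $\eps$ on the product of every two of them. Give each pair a colour $c$ with $\overline W{}^c\ge1/s$ on its product, and take a monochromatic $K_{\Delta+1}$.
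\end{proof}

Fix $\zeta>0$ with $6\zeta^2\le\eps\min_a|A_a|^2$. For an integer $\beta$, let $E$ be the space of polynomials of degree at most $\beta$ in the eigenfunctions whose eigenvalues have absolute value at least $1/\beta$. It has finite dimension. Polynomials in the eigenfunctions are dense in $L^2(\mathcal A)$, so we can fix $\beta$ such that each $1_{A_a}$ is within $\zeta$ of $E$. Call a sequence $(\varphi_i)$ in $\cM$ an \emph{asymptotic symmetry} if $\|\varphi_iW\varphi_i^{-1}-W\|\to0$.

\begin{claim}\label{cl:group}
Every asymptotic symmetry has a subsequence that converges on $E$ to an orthogonal map of $E$. The set $\cG$ of all such limits is a group.
\end{claim}

\begin{proof}
If $W^{c'}\phi=\mu\phi$ with $\mu\ne0$, then $\|(W^{c'}-\mu)\varphi_i\phi\|\to0$. The eigenvalue $\mu$ is isolated and has finite multiplicity. So, along a subsequence, $\varphi_i\phi$ converges in $L^2$ to an element of the same eigenspace. Do this for a basis of each of the finitely many eigenspaces involved in $E$. The maps $\varphi_i$ preserve products and $L^\infty$ norms. Hence they converge on $E$ to a linear isometry $E\to E$. Termwise products and inverses of such sequences are asymptotic symmetries, and converge to the products and inverses of the limits.
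\end{proof}

Let $q,q'\in X$ be at distance at most $2R^2$. Their cliques differ in $o(m)$ positions, so $\|W_q-W_{q'}\|=o(1)$. By~\eqref{eq:close}, conjugation by $\psi_q\psi_{q'}^{-1}$ changes $W$ by $o(1)$. Hence there is $g(q,q')\in\cG$ with
\begin{equation}\label{eq:g}
\big\|\big(\psi_q\psi_{q'}^{-1}-g(q,q')\big)|_E\big\|=o(1),
\end{equation}
since a sequence of pairs violating this would contradict Claim~\ref{cl:group}. Take $g(q,q)=1$. By~\eqref{eq:g}, whenever all terms are defined,
\begin{equation}\label{eq:cocycle}
\|g(q,q')g(q',q'')-g(q,q'')\|=o(1).
\end{equation}

\begin{claim}\label{cl:transport}
There are $\theta_u\in\cM$, $u\in V(H)$, such that $\|\theta_u^{-1}W_{\gamma(u)}\theta_u-W\|=o(1)$ for all $u$, and $\|(\theta_u-\theta_v)|_E\|=o(1)$ for all $uv\in E(H)$.
\end{claim}

\begin{proof}
Write $u_\ell=\gamma_\ell(u)$. Define $\sigma_{u,0}=1$ and $\sigma_{u,\ell}=g(u_\ell,u_{\ell-1})\sigma_{u,\ell-1}$, and let $\sigma_u=\sigma_{u,\ell(u)}\in\cG$. Consider an edge $uv$ with $\ell(u)\le\ell(v)$. For $\ell\le\ell(u)$ put $\delta_\ell=\|g(u_\ell,v_\ell)\sigma_{v,\ell}-\sigma_{u,\ell}\|$. Then $\delta_0=0$ and, by orthogonality,
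\[
\delta_\ell\le\delta_{\ell-1}+\|g(u_\ell,v_\ell)g(v_\ell,v_{\ell-1})-g(u_\ell,u_{\ell-1})g(u_{\ell-1},v_{\ell-1})\|.
\]
The last term is $o(1)$ by~\eqref{eq:cocycle}. It vanishes if $u_\ell=v_\ell$ and $u_{\ell-1}=v_{\ell-1}$, which by Definition~\ref{def:comb} holds for all but $2R$ values of $\ell$. Thus $\delta_{\ell(u)}=o(1)$. At most $R$ further applications of~\eqref{eq:cocycle} give
\begin{equation}\label{eq:parallel}
\|g(\gamma(u),\gamma(v))\sigma_v-\sigma_u\|=o(1).
\end{equation}

By the definition of $\cG$, there is $\tau_u\in\cM$ with $\|\tau_uW\tau_u^{-1}-W\|\le1/t$ and $\|(\tau_u-\sigma_u)|_E\|\le1/t$. Let $\theta_u=\psi_{\gamma(u)}^{-1}\tau_u$. The first assertion follows from~\eqref{eq:close}. For the second, multiply $\theta_u-\theta_v$ on the left by $\psi_{\gamma(u)}$ and use~\eqref{eq:g} and~\eqref{eq:parallel}.
\end{proof}

Take a proper colouring $a\colon V(H)\to[\Delta+1]$, and put $Y_u=\theta_u(A_{a(u)})$. For an edge $uv$, let $F_{uv}$ be the set of pairs $(\xi,\xi')$ that stand for vertices of $K_{\gamma(u)}$ and $K_{\gamma(v)}$, respectively, joined by an edge of colour $c$. Its indicator agrees with $W^c_{\gamma(u)}$ outside a set of measure $o(1)$. By Claim~\ref{cl:transport} and the choice of $E$,
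\[
|Y_v\triangle\theta_u(A_{a(v)})|\le(2\zeta+o(1))^2\le5\zeta^2.
\]
Let $S\subseteq Y_u$ and $S'\subseteq Y_v$. Applying Claim~\ref{cl:sets} to $\theta_u^{-1}(S)$ and $\theta_u^{-1}(S')\cap A_{a(v)}$, we get, for large $t$,
\begin{equation}\label{eq:dense}
|F_{uv}\cap(S\times S')|\ge|S||S'|/s-\eps|Y_u||Y_v|-5\zeta^2-o(1)\ge|S||S'|/s-2\eps|Y_u||Y_v|.
\end{equation}

Now choose points $\xi_u\in Y_u$ one at a time. For an untreated $v$, let $C_v$ be the set of $\xi\in Y_v$ with $(\xi_u,\xi)\in F_{uv}$ for all treated neighbours $u$. We keep $|C_v|\ge(2s)^{-i}|Y_v|$, where $i$ is the number of these neighbours. When $u$ is treated, consider an untreated neighbour $v$. By~\eqref{eq:dense}, the points of $C_u$ that would shrink $C_v$ by a factor of more than $2s$ form a set of measure at most $2\eps(2s)^{\Delta+1}|Y_u|\le|C_u|/(2\Delta)$. So a suitable $\xi_u\in C_u$ exists.

Sending $u$ to the vertex of $K_{\gamma(u)}$ for which $\xi_u$ stands is a homomorphism into colour $c$. This contradicts the choice of the counterexample.
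\end{proof}

\section{Proof of Theorem~\ref{thm:minor}}\label{sec:minor}

We show that drawability survives each operation in the graph minor structure theorem. \emph{Folding} along a hyperplane of $\HH^{d+1}$ means reflecting one side onto the other. It increases no distance, and it turns a $(d,k)$-drawing into a $(d,2k)$-drawing.

\begin{lem}\label{lem:closure}
Let $\mathcal C$ be drawable. Then so are the following classes.
\begin{enumerate}
\item The graphs obtained from a member of $\mathcal C$ by adding boundedly many vertices and edges.
\item The graphs of bounded degree obtained from disjoint members of $\mathcal C$, indexed by the vertices of a tree, by adding one edge between any two that are adjacent in the tree.
\end{enumerate}
\end{lem}

\begin{proof}
For (i), draw the new vertices far away. For each new edge, fold along the hyperplane bisecting its ends, which makes them coincide.

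For (ii), root the tree. Give each piece an \emph{entry vertex}, which for a piece other than the root is its end of the edge to the parent. Suppose all pieces have $(d,k)$-drawings. Working up from the leaves, we draw each piece together with its descendants in $\HH^{d+2}$. The entry vertex will be at $(0,1)$, all points will have Euclidean norm at most $4$, and each unit ball will receive at most $2k$ vertices.

First draw the piece in $\HH^{d+1}$ with its entry vertex at $(0,1)$. Fold along the unit hemisphere, so that all norms are at most $1$. For each child $c$, choose $a_c=(x_c,y_c)\in\HH^{d+1}$ within distance $1$ of the vertex to which $c$ is attached. As degrees are bounded, this can be done greedily so that the points $a_c$ are at least a constant $\delta>0$ apart. The logarithm of the Euclidean distance to a boundary point is $1$-Lipschitz, so $\|a_c\|\le e$.

Place the piece in $\HH^{d+2}$ by $(x,y)\mapsto(x,0,y)$. Place the drawing for $c$ by the isometry $\xi\mapsto(x_c,y_c,0)+\eps y_c\xi$. Its $2$-neighbourhood then lies within Euclidean distance $4e^2\eps y_c$ of $(x_c,y_c,0)$. For small $\eps=\eps(\delta)$, these neighbourhoods avoid each other and the hyperplane containing the piece, and all norms are at most $4$. The entry vertex of $c$ is at $(x_c,y_c,\eps y_c)$, so the new edges have uniformly bounded length.
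\end{proof}

For surfaces we use circle packings, which Benjamini and Schramm~\cite{BS} applied to the coarse geometry of bounded-degree planar graphs.

\begin{lem}\label{lem:surface}
The graphs of bounded degree and bounded Euler genus form a drawable class.
\end{lem}

\begin{proof}
Embed the graph $F$ in a closed surface $\Sigma$ of bounded genus. After adding handles, $\Sigma$ has negative Euler characteristic. Triangulate a thin neighbourhood of $F$ using boundedly many triangles at each vertex and edge. Along each boundary cycle, attach triangulated annuli that successively halve its length until it is a triangle. Assemble the rest of $\Sigma$ from copies of a fixed triangulated disc, pair of pants and M\"obius band. After two barycentric subdivisions we have a simplicial triangulation $F'$ of bounded degree, and $F$ lies in a bounded power of $F'$. It suffices to draw $F'$.

By the circle packing theorem~\cite{CdV,Ste}, $\Sigma$ has a hyperbolic metric with discs of centres $x_u$ and radii $r_u$, $u\in V(F')$, whose interiors are disjoint and whose tangencies realise the triangulation. (The non-orientable case follows from uniqueness on the orientable double cover.) The ring lemma~\cite{RoSu} says that if boundedly many Euclidean discs surround a disc of radius $\varrho$ in a packing, then each has radius at least $c\varrho$, for a constant $c>0$. Lift our packing to the Poincar\'e disc with $x_u$ at the origin, and let $\varrho$ be the Euclidean radius of the disc of $u$. Then $(1+2c)\varrho<1$, so $r_u=O(\varrho)$, while $r_v\ge c\varrho$ for each neighbour $v$. Thus adjacent vertices have comparable radii.

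Next, $\Sigma$ is uniformly \emph{doubling}: each ball is covered by boundedly many balls of half the radius. It is enough to check this for orientable $\Sigma$. For bounded radii it is inherited from $\HH^2$. By the collar theorem~\cite[Section~4.1]{Bus}, $\Sigma$ consists of boundedly many collars of bounded circumference and a part of bounded area where the injectivity radius is bounded below. So $\Sigma$ is within bounded distance of a union of boundedly many shortest paths. This settles large radii.

By Assouad's theorem~\cite{Ass}, a doubling space has a map $\alpha$ to $\RR^d$ with $\|\alpha(x)-\alpha(x')\|$ comparable to $\dist(x,x')^{1/2}$, where $d$ and the constants depend only on the doubling constant. Draw $u$ at $(\alpha(x_u),\sqrt{r_u})$. Edges have bounded length. Vertices drawn in one unit ball have radii comparable to some $r$, and their centres are at mutual distances comparable to $r$. By the doubling property there are boundedly many of them.
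\end{proof}

A graph is \emph{$a$-nearly embedded} if it is the union of a graph $F_0$, embedded in a closed surface of Euler genus at most $a$ with at most $a$ disjoint open discs removed, and of disjoint \emph{vortices}, one for each disc. A vortex meets $F_0$ exactly in the vertices $u_1,\dots,u_p$ that lie, in this order, on the boundary of its disc, and it has a path-decomposition $(X_1,\dots,X_p)$ with $u_i\in X_i$ and $|X_i|\le a$. In a tree-decomposition, the \emph{adhesion sets} are the intersections of adjacent bags. The \emph{torso} of a bag is the graph it induces, with its adhesion sets made into cliques.

\begin{thm}[Robertson and Seymour~\cite{RS}]\label{thm:RS}
For every $h$ there is $a$ such that every $K_h$-minor-free graph has a tree-decomposition with adhesion sets of size at most $a$ in which each torso becomes $a$-nearly embedded after deleting at most $a$ \emph{apex} vertices.
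\end{thm}

\begin{lem}\label{lem:vortex}
For all $a$ and $\Delta'$, the subgraphs of maximum degree at most $\Delta'$ of $a$-nearly embedded graphs form a drawable class.
\end{lem}

\begin{proof}
For each vertex $v$ of a vortex choose $i(v)$ with $v\in X_{i(v)}$, taking $i(u_i)=i$. Place the other vertices with $i(v)=i$ on the boundary of the disc just after $u_i$. Draw the vortex edges of the subgraph as chords in general position. An edge $vw$ with $i(v)\le i\le i(w)$ has an end in $X_i$, so each chord is crossed at most $2a\Delta'$ times. Turning the crossings into vertices shows that the subgraph lies in a bounded power of a graph covered by Lemma~\ref{lem:surface}.
\end{proof}

The last step adapts the construction of tree-partitions of Ding and Oporowski~\cite{DO}.

\begin{proof}[Proof of Theorem~\ref{thm:minor}]
We may assume that $H$ is connected. Fix a decomposition as in Theorem~\ref{thm:RS}, with a rooted tree $T$. We partition $V(H)$ recursively. At each step we have a connected set $U\subseteq V(H)$ and a non-empty set $S\subseteq U$ with $|S|\le2a\Delta$ that contains all vertices of $U$ with a neighbour outside $U$. At the start, $U=V(H)$ and $S$ is a single vertex.

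For each $v\in S$ choose a vertex of $T$ whose bag contains $v$. Let $M$ be the closure of the chosen vertices under lowest common ancestors. Then $|M|\le2|S|$, and at most two edges of $T$ leave each component of $T-M$. The new \emph{part} $P\supseteq S$ consists of the vertices of $U$ that lie in a bag of $M$. The bags meeting a component $U'$ of $H[U]-P$ all belong to one component of $T-M$. So the neighbourhood $N(U')\subseteq P$ is covered by the adhesion sets of the edges leaving that component, and $|N(U')|\le2a$. Continue with each $U'$, taking for $S'$ the vertices of $U'$ with a neighbour in $P$.

Let $H_P$ be $H[P]$ with $S$ and all the sets $N(U')$ made into cliques. It has bounded degree. Delete from it the set $S$, the apex vertices of the torsos at $M$, and the adhesion sets of all tree edges that are incident with $M$ and lie on a path between two vertices of $M$. Only boundedly many vertices are deleted. Each remaining vertex lies in exactly one bag of $M$, and each remaining edge of $H$ lies inside one such bag. What remains of a set $N(U')$ lies in a single adhesion set, and so is a clique of a torso. Hence we are left with a disjoint union of bounded-degree subgraphs of $a$-nearly embedded graphs. By Lemmas~\ref{lem:vortex} and~\ref{lem:closure}(i), the graphs $H_P$ form a drawable class.

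Finally, take the union of the graphs $H_P$ and, for each $U'$, add one edge of $H$ between $N(U')$ and $S'$. The resulting graphs $H'$ form a drawable class by Lemma~\ref{lem:closure}(ii). Every edge of $H$ between different parts joins some $N(U')$ to the corresponding $S'$, and both sets are cliques in $H'$. Thus $H\subseteq(H')^3$, and the theorem follows.
\end{proof}

\end{document}
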